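\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\renewcommand{\phi}{\varphi}
\newcommand{\mc}{\mathcal}
\newcommand{\loopg}{\mc{L}}
\newcommand{\curveg}{\mc{C}}
\newcommand{\EL}{\mc{EL}}
\newcommand{\spn}[1]{\langle #1 \rangle}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\QI}{QI}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\title{Quasi-isometries of the loop graph of an infinite-genus surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the loop graph of every surface of infinite genus is quasi-isometrically rigid: any quasi-isometry from it to the loop graph of an infinite-type surface is at bounded distance from the map induced by a homeomorphism. No assumption is made on the space of ends. Thus the large-scale geometry of the loop graph determines the surface, and the extended based mapping class group is the full quasi-isometry group of the graph. This is an infinite-genus counterpart of the theorem of Rafi and Schleimer for curve graphs.
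\end{abstract}

\section{Introduction and Main Result}\label{intro}

Two rigidity theorems explain why the curve graph of a finite-type surface captures so much of its mapping class group. Ivanov \cite{ivanov}, Korkmaz \cite{kork}, and Luo \cite{luo} proved that, outside a few small cases, its automorphisms come from homeomorphisms. Rafi and Schleimer \cite{RS}, building on work of Behrstock, Kleiner, Minsky, and Mosher \cite{BKMM}, proved the same for its quasi-isometries, up to bounded error.

The first theorem holds for infinite-type surfaces too, by work of Hern\'andez Hern\'andez, Morales, and Valdez \cite{HMV} and of Bavard, Dowdall, and Rafi \cite{BDR}. The second cannot, because the curve graph is bounded. Its usual replacement is the loop graph, studied by Bavard \cite{bavard} for the plane minus a Cantor set and by Aramayona, Fossas, and Parlier \cite{AFP} and Bavard and Walker \cite{BW} in general. This graph is hyperbolic and unbounded, and Schaffer-Cohen \cite{SC} showed that its automorphisms are mapping classes.

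Applications of the loop graph mostly use its large-scale geometry, so one wants to know how much of the surface that geometry retains. Aougab and Loving \cite{AL} address this question for arc graphs of compact surfaces with one boundary component. In infinite type, work so far has concerned quasi-isometric models \cite{SC2} and invariants such as asymptotic dimension \cite{kop}. We know of no earlier quasi-isometric rigidity theorem for a graph associated to a surface of infinite genus.

Our surfaces are connected, oriented, and without boundary. Given a basepoint $p \in \Sigma$, a \emph{loop} is an essential unoriented simple closed curve based at $p$, up to isotopy fixing $p$. Loops are the vertices of the \emph{loop graph} $\loopg(\Sigma,p)$, and two of them are adjacent when they can be drawn to meet only at $p$. We write $\MCG^*(\Sigma,p)$ for the group of homeomorphisms of the pair $(\Sigma,p)$, of either orientation, up to isotopy fixing $p$.

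\begin{theorem}\label{main}
Let $\Sigma$ be a surface of infinite genus, let $\Sigma'$ be any infinite-type surface, and let $f\colon \loopg(\Sigma,p) \to \loopg(\Sigma',p')$ be a quasi-isometry. Then there is a homeomorphism $\phi\colon(\Sigma,p)\to(\Sigma',p')$ such that
\[ \sup_y d(f(y),\phi(y)) < \infty. \]
The homeomorphism is unique up to isotopy, and the supremum is bounded in terms of the quasi-isometry constants of $f$ alone.
\end{theorem}

\begin{cor}
If $\Sigma$ has infinite genus, then the natural map $\MCG^*(\Sigma,p) \to \QI(\loopg(\Sigma,p))$ is an isomorphism. Two surfaces of infinite genus have quasi-isometric loop graphs if and only if they are homeomorphic. In particular, loop graphs fall into continuum many quasi-isometry classes.
\end{cor}

Rafi and Schleimer detect subsurface projections by measuring the length of a detour around a ball, and then pass to the locally finite marking graph. We keep the idea of measuring detours. But we have no marking graph, and the set of loops missing a subsurface is usually unbounded, so balls do not suffice. Our program is as follows.
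\begin{enumerate}
\item Show that a quasiconvex set of finite asymptotic dimension can always be avoided, with detours whose length is controlled by intersection numbers (Section \ref{avoid}).
\item Show that the only other obstruction to a short detour comes from a \emph{core}, a finite-type subsurface containing $p$ whose complement is connected (Section \ref{useful}).
\item Deduce that a quasi-isometry matches up the cores of the two surfaces (Section \ref{cores}).
\item Use finite-type rigidity to obtain a homeomorphism on each sufficiently large core, and assemble these (Sections \ref{local} and \ref{global}).
\end{enumerate}
The first three steps work for all infinite-type surfaces. The last uses infinite genus. We do not prove rigidity in finite genus, or for arc graphs relative to several punctures.

Several ideas are borrowed. Step 1 rests on Gabai's description of ending lamination spaces \cite{gabai2}, whose dimension Kopreski \cite{kop} used to bound asymptotic dimension from below. Step 2 is modeled on the tight geodesics of Masur and Minsky \cite{MM}. Step 4 uses tethers, as in Hatcher and Vogtmann \cite{HV}, and pairs of curves meeting once, as in Schmutz Schaller \cite{schmutz} and Hern\'andez Hern\'andez and Valdez \cite{HHV}.

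\section{Subsurfaces of infinite-type surfaces}\label{general}

Until Section \ref{local}, $\Sigma$ is any infinite-type surface. We delete the basepoint, regard $p$ as a puncture, and write $\loopg(\Sigma)$. Fix a complete hyperbolic metric equal to its convex core, and realize curves and loops as geodesics. We write $i$ for intersection number and $N_r$ for the closed $r$-neighborhood. A \emph{ray} in a hyperbolic graph is a quasigeodesic ray with fixed constants.

A \emph{witness} is a finite-area component $U$, containing the cusp $p$, of the complement of finitely many disjoint simple closed geodesics. The ends of $U$ other than $p$ are its \emph{holes}. Each hole is a puncture of $\Sigma$ or a side of a boundary curve. A boundary curve may have $U$ on both sides. We call $U$ a \emph{core} if $\Sigma\setminus U$ is connected, in which case no boundary curve has $U$ on both sides.

Let $\loopg(U)$ be the set of loops in $U$, and let $\kappa(U)$ be the largest number of disjoint ones. The function $\kappa$ is strictly increasing under inclusion, and a bound on $\kappa$ leaves finitely many topological types. If $U$ is a pair of pants, then $\loopg(U)$ is a single loop. A finite nonempty set $S$ of loops lies in a smallest witness $F(S)$, which it \emph{fills}. For a curve $c$, let $\loopg_c$ be the set of loops disjoint from $c$.

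\begin{fact}[\cite{HPW}, \cite{AFP}]\label{unicorn}
Loop graphs are connected and hyperbolic, with a universal constant. The unicorn loops of two oriented loops $y,y'$, that is, the simple loops formed from an initial segment of each, make up a path from $y$ to $y'$ of length at most $i(y,y')+1$. This path is at universally bounded Hausdorff distance from any geodesic joining $y$ to $y'$. The graph of arcs with ends in a finite set of punctures of an infinite-type surface is connected and unbounded.
\end{fact}

A \emph{tether} is an embedded arc from $p$ to a curve. Its \emph{lasso} is the loop that follows the tether, goes around the curve, and returns. By the usual surgery, two tethers to the same side of a curve are joined by a sequence of such tethers in which consecutive terms are disjoint. This remains true in the complement of a fixed subsurface or loop.

Let $U$ be a witness. If an oriented loop $y$ leaves $U$, then its initial segment in $U$ is a tether to $\partial U$, and we let $\lambda_U(y)$ be its lasso. If $y\subset U$, put $\lambda_U(y)=y$. For all choices of orientation,
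\begin{equation}\label{lasso}
i(\lambda_U(y),\lambda_U(y')) \le 4\,i(y,y')+4.
\end{equation}
So $\lambda_U$ is a coarsely Lipschitz retraction, and $\loopg(U)$ is quasi-isometrically embedded and quasiconvex, all with universal constants.

\begin{lemma}\label{middle}
For every $r$ there is a $D$ with the following property. If $y$ and $y'$ are within $r$ of $\loopg(U)$, then every unicorn loop $z$ of $y,y'$ at distance at least $D$ from both lies in $U$.
\end{lemma}
\begin{proof}
Lift the two initial segments forming $z$ to geodesic rays in the universal cover that start at cusps $\tilde p,\tilde p'$ and meet at a point $x$. Suppose $z\not\subset U$. Then the lifts $\tilde U,\tilde U'$ at these cusps are distinct. The geodesic from $\tilde p$ to $\tilde p'$ leaves $\tilde U$ through a line $B$ and enters $\tilde U'$ through a line $B'$. The open half-planes bounded by $B$ and $B'$ and containing $\tilde U$ and $\tilde U'$ are disjoint, so we may assume that $x$ is not in the first. Then the lift of $y$ also leaves $\tilde U$ through $B$, and $\lambda_U(y)=\lambda_U(z)$.

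By Fact \ref{unicorn} and quasiconvexity, $z$ is at bounded distance from $\loopg(U)$. So $y$ and $z$ are both at bounded distance from their common image under $\lambda_U$, with bounds depending only on $r$.
\end{proof}

Now let $V$ be a witness other than a pair of pants. Let $\curveg(V)$ be its curve graph and $\EL(V)$ its space of ending laminations. Define a coarsely Lipschitz map $\pi_V\colon\loopg(\Sigma)\to\curveg(V)$ by sending $y$ to a curve of $V$ disjoint from $\lambda_V(y)$.

\begin{lemma}\label{curvegraph}
Let $V$ be a witness other than a pair of pants.
\begin{enumerate}
\item[(a)] The map $\pi_V$ is a quasi-isometry to $\curveg(V)$ from the graph obtained from $\loopg(V)$ by coning off the sets $\loopg(V)\cap\loopg_c$, for $c\in\curveg(V)$.
\item[(b)] The map $\pi_V$ identifies $\EL(V)$ homeomorphically with a dense subset of $\partial\loopg(V)$. Every loop of $V$ is universally close to the center of an ideal triangle of $\loopg(V)$, whose vertices can be chosen in any dense set.
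\item[(c)] If a curve $c$ of $\Sigma$ meets $V$, then $\pi_V(\loopg_c)$ has universally bounded diameter. Hence $\loopg(V)$ lies in a bounded neighborhood of $\loopg(U)$ only if $V\subset U$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $V$ is a four-holed sphere, its loops and curves are in bijection, and $\loopg(V)$ is quasi-isometric to the Farey graph. Otherwise, any two disjoint curves of $V$ miss a common loop. This gives (a).

The sets coned off are uniformly quasiconvex, so geodesics map to unparametrized quasigeodesics \cite{KR}. By \cite[Theorem 3.2]{DT}, the endpoints of rays with unbounded image form a subspace of $\partial\loopg(V)$ homeomorphic to $\partial\curveg(V)$, which is $\EL(V)$ by \cite{klarreich}. This subspace is invariant under the pure mapping class group of $V$, whose action is cobounded and non-elementary, so it is dense. Every loop of $V$ lies in a four-holed sphere witness inside $V$, which supplies the triangle.

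For (c), if $y\in\loopg_c$ then $\lambda_V(y)$ meets a fixed component of $c\cap V$ at most twice. If $V\not\subset U$, apply this to a boundary curve of $U$ that meets $V$, and recall that $\curveg(V)$ is unbounded.
\end{proof}

\begin{fact}[\cite{FS}]\label{asdim}
For every witness $U$, the graph $\loopg(U)$ has finite asymptotic dimension.
\end{fact}

\begin{fact}[\cite{gabai1}, \cite{gabai2}]\label{gabai}
The ending lamination space of a twice-punctured torus is connected. That of a sphere with $m+4$ punctures is homeomorphic to the N\"obeling space, which consists of the points of $\mathbb{R}^{2m+1}$ with at most $m$ rational coordinates.
\end{fact}

\section{Avoiding a small set}\label{avoid}

To keep constants out of the way, fix a nonprincipal ultrafilter $\omega$ on $\mathbb{N}$. In Sections \ref{avoid}--\ref{cores}, a loop, witness, or set of loops means a sequence of such objects, and assertions are made for $\omega$-almost every index. A numerical quantity is \emph{finite} if it is bounded on a set in $\omega$. Constant sequences are \emph{standard}. Paths always have finite length.

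Two loops are \emph{compatible} if their intersection number is finite. Compatible loops are at finite distance, but compatibility is not transitive. A \emph{chain} is a finite list of loops in which consecutive terms are compatible. A \emph{configuration} is a finite nonempty set of pairwise compatible loops. A loop is compatible with a set if it is compatible with each member.

A configuration $S$ has only finitely many possible topological types. So it has a \emph{model}: a fixed surface $M$, with homeomorphisms $M\to F(S)$ carrying a fixed set of loops to $S$. Let $\spn{S}$ be the set of images of fixed loops of $M$. We use three elementary observations.
\begin{enumerate}
\item[(C1)] A loop compatible with $S$ is compatible with every loop of $\spn S$. Indeed, each of the latter is homotopic to a concatenation of finitely many subarcs of $S$.
\item[(C2)] Let $y,y'$ be compatible with $S$, and suppose their arcs outside $F(S)$ can be made disjoint by sliding endpoints along $\partial F(S)$. Then $y$ becomes compatible with $y'$ after applying (possibly infinite) powers of the Dehn twists about the boundary curves that both cross. Indeed, inside $F(S)$ both consist of finitely many arcs of finitely many types, so only twisting can create infinitely many intersections.
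\item[(C3)] An essential arc $e$ outside $F(S)$, with endpoints on $\partial F(S)$, can be closed up inside $F(S)$ to a loop $z$ compatible with $S$. If $e$ is a component of $y\setminus F(S)$ for a loop $y$, we can twist $z$ about $\partial F(S)$ so that its annular projections to the boundary curves it crosses are at finite distance from those of $y$. We then call $z$ a \emph{surgery} of $y$ along $S$.\footnote{The component $e$ is a single point if $y$ crosses a curve with $F(S)$ on both sides. In that case $z$ crosses this curve once.}
\end{enumerate}

Call a set $Q$ of loops \emph{small} if it is quasiconvex and has finite asymptotic dimension, uniformly along the sequence. The second condition means that for some $n$ and every $s$, there is a cover of $Q$ by sets of uniformly bounded diameter such that each $s$-ball meets at most $n+1$ of them. Quasi-isometries preserve smallness. By Fact \ref{asdim}, $\loopg(U)$ is small whenever $\kappa(U)$ is finite.

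\begin{prop}\label{around}
Let $Q$ be small and $K$-quasiconvex, and let $r$ be finite. There are finite numbers $R$ and $\kappa_0$, with $R$ depending only on $r$ and $K$, such that the following hold.
\begin{enumerate}
\item[(a)] Two compatible loops at distance at least $R$ from $Q$ are joined by a path outside $N_r(Q)$.
\item[(b)] For every configuration $S$ and every finite $\rho$, some loop compatible with $S$ is at distance at least $\rho$ from $Q$.
\item[(c)] If $\kappa(F(S))\ge\kappa_0$, the loop in (b) can be taken in $\spn S$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $n$ bound the asymptotic dimension of $Q$. We begin with a fixed sphere $V$ with $m+4$ punctures, where $m\ge n+2$, and a sequence of homeomorphisms from $V$ onto witnesses. For a fixed loop $y$ of $V$, let $u(y)\in\mathbb{N}\cup\{\infty\}$ be the $\omega$-limit of the distance from its image to $Q$. We claim that $u$ takes arbitrarily large values, and that for suitable $R$, any two loops with $u\ge R$ are joined in $\loopg(V)$ by a path on which $u>r$. We may assume $u$ is finite.

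Let $\Lambda\subset\partial\loopg(V)$ consist of the endpoints of rays along which $u$ is bounded. Choose a ray $\gamma_\xi$ from a fixed base vertex to each boundary point $\xi$. By quasiconvexity, $\Lambda$ is closed, and the rays to $\Lambda$ all lie in one sublevel set $A$ of $u$. Also $u(\gamma_\xi(t))\to\infty$ locally uniformly for $\xi\notin\Lambda$.

The set $A$ has asymptotic dimension at most $n$. Fix $s$ large compared to the hyperbolicity constant, and take a cover of $A$ as in the definition. For each member $B$ of the cover, consider
\[ \{\xi\in\Lambda : d(\gamma_\xi(t),B)\le s\}. \]
The interiors of these sets cover $\Lambda$ with multiplicity at most $n+1$, and their visual diameters tend to zero as $t\to\infty$. So every compact subset of $\Lambda$ has topological dimension at most $n$.

Identify $\EL(V)$ with the N\"obeling space. Its complement in $\mathbb{R}^{2m+1}$ is a countable union of affine $m$-planes. Given $\xi,\xi'\in\EL(V)$, a generic affine $(m-1)$-plane $H$ therefore spans with each of them an $m$-plane contained in $\EL(V)$. The set $\Lambda$ meets each of these two planes in a closed set of dimension at most $m-2$. Such a set is nowhere dense, does not separate the plane, and does not contain $H$ \cite[Chapter IV]{HW}. Hence $\EL(V)\setminus\Lambda$ is dense and path connected. In particular $u$ is unbounded.

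Suppose $u(y),u(y')\ge R$. By Lemma \ref{curvegraph}(b), $y$ is close to the center of an ideal triangle with vertices in $\EL(V)\setminus\Lambda$. At least one of the three rays from $y$ does not head toward $Q$. Along it, $u\ge R-C$ for a constant $C$ depending only on $K$. Choose such a ray for $y'$ too, and join the two endpoints by a path in $\EL(V)\setminus\Lambda$. For large $t$, the points $\gamma_\xi(t)$ with $\xi$ on this path are all very far from $Q$, and nearby values of $\xi$ give points at bounded distance. This proves the claim, with $R$ depending only on $r$ and $K$.

A witness with large $\kappa$ contains a planar witness with many holes, so the claim gives (c). For (a) and (b), let $S$ be a configuration. Since $\Sigma$ has infinite type, we can enlarge its model $M$ so that a curve $\gamma$ disjoint from $S$ cuts off a disk $P$ with $n+4$ holes, on the side away from $S$. For every tether $t$ to $\gamma$ in $M\setminus P$, a neighborhood $V_t$ of $t\cup P$ is a planar witness to which the claim applies. This gives (b).

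If $t$ and $t'$ are disjoint, then $V_t$ and $V_{t'}$ lie in a common planar witness. Each $y\in S$ is disjoint from some tether $t$, and then $y$ and $V_t$ lie in a common planar witness. Now (a) follows by taking $S=\{y,y'\}$ and applying the claim along a sequence of successively disjoint tethers.
\end{proof}

We will need to keep away from many witnesses at once.

\begin{lemma}\label{plus}
Let $Q$ be a standard small set, and let $R,k\in\mathbb{N}$. The union $Q(R,k)$ of $N_R(Q)$ and all the sets $\loopg(U)$ that meet $N_R(Q)$ and have $\kappa(U)\le k$ is small.
\end{lemma}
\begin{proof}
Quasiconvexity is clear. For the dimension, we induct on $k$, with $R$ arbitrary. The case $k=0$ is trivial.

Let $U\ne U'$ be witnesses in the union with $\kappa(U)=\kappa(U')=k$. Suppose that $y\in\loopg(U)$ is within $s$ of $\loopg(U')$. Consider a shortest geodesic from $y$ to $Q$. Apart from an initial segment of length about $s$ and a final segment of length about $R$, it stays universally close to both $\loopg(U)$ and $\loopg(U')$. If what remains is long, Lemma \ref{middle} gives loops lying in both $U$ and $U'$, one within $s+D$ of $y$ and one within $R+D$ of $Q$. Here $D$ does not depend on $s$. These loops fill a witness with $\kappa<k$.

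So whether or not the geodesic is long, $y$ lies in a neighborhood of $Q(R+D,k-1)$ of radius bounded in terms of $s$. Outside this neighborhood, the sets $\loopg(U)$ in question are pairwise $s$-separated. They have uniformly finite asymptotic dimension, and the neighborhood has finite asymptotic dimension, independent of $s$, by induction. These are the hypotheses of the infinite union theorem of Bell and Dranishnikov \cite{BD}, which gives the result.
\end{proof}

\section{Building a useful path}\label{useful}

Let $U$ be a core, and let $y,y'$ be loops not contained in $U$. Define $d_U(y,y')$ to be the diameter of the set of arcs of $y\setminus U$ and $y'\setminus U$ in the arc graph of $\Sigma\setminus U$, where endpoints slide along $\partial U$. When $\partial U$ is a single curve, we add the distance between the annular projections of $y$ and $y'$ to that curve. The triangle inequality holds for $d_U$.

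\begin{lemma}\label{coords}
Let $U$ be a core and $S$ a configuration.
\begin{enumerate}
\item[(a)] The quantity $d_U$ is finite between the ends of any chain, or any path, that avoids $\loopg(U)$.
\item[(b)] If $S\subset U$ and $z\not\subset U$ is a surgery of $y$ along $S$, then $y\not\subset U$ and $d_U(y,z)$ is finite.
\item[(c)] Suppose $F(S)=U$. Let $y,y'\not\subset U$ be compatible with $S$, with $d_U(y,y')$ finite. Then $y$ and $y'$ are joined by a chain of loops that are compatible with $S$ and not contained in $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) holds because distances in arc graphs and annular graphs are bounded by intersection numbers.

For (b), lift the common arc of $y$ and $z$ to the universal cover. The lifts of $y$ and $z$ along it cross the same two lifts of $\partial F(S)$, and hence the same lifts of $\partial U$ between them. So each arc of $z\setminus U$ is isotopic to an arc of $y\setminus U$. The annular projections to a curve of $\partial U$ crossed by $z$ also agree up to finite error. For a curve that belongs to $\partial F(S)$ as well, this was arranged in (C3).

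For (c), take a path $e_0,\dots,e_m$ in the arc graph from an arc of $y$ to an arc of $y'$. By (C2) and (C3), we can close these arcs up, one at a time, to obtain a chain $y,z_0,\dots,z_m$ of the required kind. There is a product $T$ of powers of boundary twists such that $Tz_m$ is compatible with $y'$. If $\partial U$ is a single curve, the annular term of $d_U$ shows that the exponent of $T$ is finite, and we are done.

Otherwise, we apply the factors of $T$ one at a time. Let $z$ be the current loop and $\beta$ a boundary curve. Choose a loop compatible with $S$ and $z$ that leaves $U$ but crosses only a boundary curve other than $\beta$. It is compatible with $T_\beta^N z$ for every $N$, so it joins $z$ to $T_\beta^N z$.
\end{proof}

For the rest of this section, fix $Q,r,R,\kappa_0$ as in Proposition \ref{around}. A loop is \emph{far} if its distance from $Q$ is at least $R$. Write $y\sim y'$ if $y$ and $y'$ are joined by a path outside $N_r(Q)$. A configuration $S$ is \emph{trapped} if no loop of $\spn S$ is far. In that case $\kappa(F(S))<\kappa_0$. A core is \emph{trapped} if some trapped configuration fills it.

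\begin{prop}\label{detour}
Let $b,b'$ be far loops at finite distance, neither of which lies in a trapped core. If $d_U(b,b')$ is finite for every trapped core $U$, then $b\sim b'$.
\end{prop}
\begin{proof}
Call a loop $y$ \emph{admissible} if $d(y,b)$ is finite and $d_U(y,b)$ is finite for every trapped core $U$ not containing $y$. Call a configuration \emph{good} if its loops are admissible, one of them is far, and no trapped core contains all of them. Thus $\{b\}$ and $\{b'\}$ are good. By Lemma \ref{coords}(a), a loop compatible with a good configuration is admissible. The far loops of a good configuration are all equivalent by Proposition \ref{around}(a), so we may write $C\sim C'$ for good configurations.

\medskip\noindent\emph{Step 1: extending configurations.}
Let $\mc U$ be a family of trapped cores. Let $S$ be a configuration such that $d_U(y,b)$ is finite whenever $y\in S$, $U\in\mc U$, and $y\not\subset U$. We claim that $S$ extends to a configuration with the same property that lies in no member of $\mc U$.

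If $S$ lies in a member of $\mc U$, then $b\not\subset F(S)$. Add to $S$ a surgery $z$ of $b$ along $S$. Let $U\in\mc U$ with $z\not\subset U$. Then $d_U(z,b)$ is finite, by Lemma \ref{coords}(b) if $S\subset U$ and by Lemma \ref{coords}(a) otherwise. Each such addition increases $\kappa(F(S))$, so the process stops.

Apply this to the family of all trapped cores, and then add a far loop using Proposition \ref{around}(b). We find that every configuration of admissible loops is contained in a good one.

\medskip\noindent\emph{Step 2: the induction.}
We prove that $C\sim C'$ whenever the good configurations $C,C'$ contain a common set $S$. We allow $S=\emptyset$, with $F(S)=\emptyset$ and $\kappa=0$; this case is the proposition. The proof is by descending induction on $\kappa(F(S))$.

If $S$ is nonempty and not trapped, then $\spn S$ contains a far loop. By (C1) it is compatible with both $C$ and $C'$, so $C\sim C'$. This covers all cases with $\kappa(F(S))\ge\kappa_0$.

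Now suppose that $S$ is empty or trapped. Let $\Delta$ be the set of loops compatible with $S$ and not contained in $F(S)$. It suffices to find a chain $z_0,\dots,z_m$ of admissible loops in $\Delta$, with $z_0$ compatible with $C$ and $z_m$ compatible with $C'$. Indeed, by Step 1 we can then choose good configurations $C_j\supset S\cup\{z_{j-1},z_j\}$. Consecutive terms of
\[ C\cup\{z_0\},\ C_1,\ \dots,\ C_m,\ C'\cup\{z_m\} \]
share a set $S\cup\{z_j\}$, which fills a larger witness than $S$, so the inductive hypothesis applies.

Suppose $\Sigma\setminus F(S)$ is disconnected. Working in a model for $C$, enlarged if necessary, choose $z_0\in\Delta$ compatible with $C$ that meets only one component of $\Sigma\setminus F(S)$. Likewise choose $z_1\in\Delta$ compatible with $C'$ that meets only a different component. Both are admissible, and they are compatible by (C2).

In the remaining case, $S$ is empty or $F(S)$ is a trapped core. Then $C$ and $C'$ each contain a loop of $\Delta$. These two loops are joined by a chain in $\Delta$, because they are at finite distance if $S=\emptyset$, and by Lemma \ref{coords}(c) otherwise. It remains to make the chain admissible.

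\medskip\noindent\emph{Step 3: tightening.}
Let $y_0\in\Delta$ be admissible, and let $y_0,\dots,y_n$ be a shortest chain in $\Delta$ whose last term is compatible with $C'$. Suppose $n\ge1$. We will modify $y_1,\dots,y_{n-1}$ so that $y_1$ is admissible. Repeating the argument from $y_1$ then finishes the proof.

Call a trapped core $U$ \emph{relevant} if it contains $S\cup\{y_0\}$. If $U$ is not relevant and $y_1\not\subset U$, then $d_U(y_1,b)$ is finite, since $y_1$ is compatible with the admissible loops $S\cup\{y_0\}$. So only relevant cores matter. Note also that
\begin{equation}\label{tail}
d_U(y_1,b) \text{ is finite if none of } y_1,\dots,y_n \text{ lies in } U.
\end{equation}

For $j=n,n-1,\dots,2$ in turn, do the following. If no relevant core contains $y_j$, do nothing. Otherwise, let $G$ be the witness filled by $S\cup\{y_0,y_j\}$, together with any boundary curves that have this witness on both sides. Every relevant core containing $y_j$ contains $G$. In particular $\kappa(G)<\kappa_0$. There are two cases.

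\emph{Case A: $\partial F(S)\subset G$.} Replace $y_1,\dots,y_{j-1}$ by their images under $\lambda_G$. By (\ref{lasso}) we still have a chain of loops compatible with $S$. A lasso around a curve of $\partial G$ cannot lie in $F(S)$, because the closure of $F(S)$ lies in $G$. So the chain is still in $\Delta$. Now every relevant core containing $y_j$ contains $y_1,\dots,y_{j-1}$, and later applications of Case A preserve this property.

\emph{Case B: some curve $\beta$ of $\partial F(S)$ lies in $\partial G$.} The component $Y$ of $\Sigma\setminus G$ containing $\beta$ is not a curve. By adding surgeries of loops of $G$, extend $S\cup\{y_0\}$ to a configuration filling $G$. Apply Step 1 to this configuration and to the family $\mc U$ of trapped cores containing $G$, for which its hypothesis is vacuous. Call the result $E$.

Working in a model for $E$, enlarged if necessary, choose a loop $y^*$ compatible with $E$ that consists of two arcs in $F(S)$ and an essential arc in $Y$ with both ends on $\beta$. Then $y^*\in\Delta$. It is compatible with $y_0\in E$, and with $y_j$ by (C2), since $y_j$ misses $Y$. As the chain was shortest, $j=2$. Replace $y_1$ by $y^*$.

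We check that $y_1$ is now admissible. Let $U$ be relevant, with $y_1\not\subset U$. If Case B did not occur, then $U$ contains no $y_j$ with $j\ge1$, and (\ref{tail}) applies. Suppose Case B occurred. If $y_2\not\subset U$, then $U$ contains no $y_j$ with $j\ge 2$, and (\ref{tail}) applies again. If $y_2\subset U$, then $U\in\mc U$. So some loop of $E$ is not in $U$ and has finite $d_U$-distance from $b$. Since $y_1$ is compatible with that loop, $d_U(y_1,b)$ is finite.
\end{proof}

\section{Recognizing cores}\label{cores}

Let $f\colon\loopg(\Sigma)\to\loopg(\Sigma')$ be a quasi-isometry, with quasi-inverse $g$. From now on, a constant is \emph{uniform} if it depends only on the quasi-isometry constants of $f$.

\begin{theorem}\label{corethm}
Let $\Sigma$ and $\Sigma'$ be any infinite-type surfaces. For every standard core $W\subset\Sigma$ other than a pair of pants, there is a unique standard core $\Phi(W)\subset\Sigma'$ such that $f(\loopg(W))$ and $\loopg(\Phi(W))$ are at finite Hausdorff distance. This distance is uniformly bounded. The map $\Phi$ is an isomorphism between the sets of such cores, ordered by inclusion.
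\end{theorem}
\begin{proof}
Let $Q=f(\loopg(W))$, a standard small set. Choose a uniform $r$ such that $g$ turns paths outside $N_r(Q)$ into paths that avoid $\loopg(W)$, after short gaps are filled in. Let $R,\kappa_0$ be given by Proposition \ref{around}, and use the terminology of Section \ref{useful} in $\Sigma'$. The set $Q^+=Q(R,\kappa_0)$ of Lemma \ref{plus} is small, and it contains $\loopg(U)$ for every trapped core $U$. So a loop outside $Q^+$ is far and lies in no trapped core.

Similarly, choose a uniform $r_1$ such that, for every witness $U$ of $\Sigma'$, the map $f$ turns paths outside $N_{r_1}(g(\loopg(U)))$ into paths that avoid $\loopg(U)$. Let $R_1$ be the corresponding uniform constant from Proposition \ref{around}. Fix a finite $\rho\ge R_1$ so large that a loop at distance at least $\rho$ from $g(Q^+)$ is not in $W$ and has its image under $f$ outside $Q^+$. Call such loops \emph{generic}.

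By Proposition \ref{around}(b), there is a standard generic loop $b$. Let $\sigma$ be a standard configuration filling $W$. The arc graph of $\Sigma\setminus W$ is unbounded, so (C3) gives a loop $z$ compatible with $\sigma$ such that $d_W(b,z)$ is infinite. Let $b'$ be a generic loop compatible with $\sigma\cup\{z\}$. Then $d(b,b')$ is finite and $d_W(b,b')$ is infinite, so
\begin{equation}\label{notsim}
f(b)\not\sim f(b').
\end{equation}
By Proposition \ref{detour}, there is a trapped core $U$ with $d_U(f(b),f(b'))$ infinite. Call any such core a \emph{partner}.

\medskip\noindent\emph{The partner is standard and unique, and $Q$ is uniformly close to $\loopg(U)$.}
Every standard loop $y$ in $W$ is compatible with $b$ and with $b'$. Suppose such a $y$ were at distance at least $R_1$ from the small set $g(\loopg(U))$. Then Proposition \ref{around}(a) would join $b$ to $y$ and $y$ to $b'$ outside the $r_1$-neighborhood of that set. Applying $f$ would give a path from $f(b)$ to $f(b')$ avoiding $\loopg(U)$, contrary to Lemma \ref{coords}(a). Hence every standard point of $Q$ is uniformly close to $\loopg(U)$.

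By Lemma \ref{curvegraph}(b), each standard point of $Q$ is uniformly close to the middle of arbitrarily long geodesics with standard endpoints in $Q$. By Fact \ref{unicorn} and Lemma \ref{middle}, it is therefore uniformly close to a standard loop contained in $U$. Since $\kappa(U)<\kappa_0$, finitely many of the standard loops in $U$ fill a standard witness $U_0\subset U$ that contains them all. So
\[ Q\subset N_D(\loopg(U_0)) \]
for a uniform $D$. This is an inclusion of standard sets, so it holds for sequences as well. As $Q$ is unbounded, $U_0$ is not a pair of pants.

Let $S$ be a trapped configuration such that $V=F(S)$ is not a pair of pants. Then $\spn S\subset N_{R+D}(\loopg(U_0))$, while $\pi_V(\spn S)$ is unbounded. By Lemma \ref{curvegraph}(c), no boundary curve of $U_0$ meets $V$, so $V\subset U_0$. Taking $V=U$ shows that $U=U_0$ is standard. It also follows that $U$ contains every trapped core other than a pair of pants. In particular any two partners contain each other, so the partner is unique.

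\medskip\noindent\emph{The set $\loopg(U)$ lies in $N_R(Q)$.}
Let $\tau$ be a standard configuration filling $U$, and let $z'$ be a surgery of $f(b')$ along $\tau$. Choose a loop $b''$ outside $Q^+$ and compatible with $\tau\cup\{z'\}$. Then $d_U(b'',f(b'))$ is finite.

Let $U_1\ne U$ be another trapped core. It does not contain $U$, so it does not contain $\tau$. Both $f(b)$ and $b''$ are compatible with $\tau$, so $d_{U_1}(f(b),b'')$ is finite. Since $U_1$ is not a partner, $d_{U_1}(f(b),f(b'))$ is finite too. Thus Proposition \ref{detour} gives $b''\sim f(b')$.

If a standard loop $y$ in $U$ were far, it would be compatible with $f(b)$ and with $b''$. Then $f(b)\sim y\sim b''\sim f(b')$, contrary to (\ref{notsim}). So $\loopg(U)\subset N_R(Q)$.

Put $\Phi(W)=U$. By Lemma \ref{curvegraph}(c), $\Phi(W)$ is unique and $\Phi$ preserves inclusion. The same construction applied to $g$ gives the inverse of $\Phi$.
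\end{proof}

\section{Constructing homeomorphisms on cores}\label{local}

We now assume that $\Sigma$ has infinite genus. We have no more need of sequences, and from here on cores are never pairs of pants. An \emph{extra puncture} of a core is a puncture of the ambient surface, other than the basepoint, that it contains.

\begin{lemma}\label{types}
The bijection $\Phi$ and its inverse preserve planarity, and they preserve the property of having at most one extra puncture.
\end{lemma}
\begin{proof}
A minimal core is a four-holed sphere or a one-holed torus punctured at the basepoint. A core is nonplanar exactly when it contains a minimal core of the second kind. The boundary of $\loopg(U)$ is totally disconnected for the first kind. For the second kind it contains a nontrivial connected set, by Lemma \ref{curvegraph}(b) and Fact \ref{gabai}. So $\Phi$ preserves the two kinds, and hence planarity.

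Say that a core \emph{covers} $U$ if it is minimal among the cores strictly containing $U$. We claim that a planar core $U$ has a nonplanar cover if and only if $\partial U$ is disconnected. If $\partial U$ is disconnected, attach a band joining two boundary curves. The result is a nonplanar core, and it covers $U$ because strictly nested cores have different Euler characteristics. If $\partial U$ is connected and $U_1\supset U$ is nonplanar, then $U_1\setminus U$ contains a nonseparating arc with ends on $\partial U$. Attaching a band along it gives a planar core strictly between $U$ and $U_1$.

So $\Phi$ preserves the class of planar cores with connected boundary. A core has at least two extra punctures exactly when it contains a core of this class.
\end{proof}

\begin{fact}[\cite{RS}, with \cite{ivanov,kork,luo}]\label{RSfact}
Let $V,V'$ be finite-type surfaces, where $V$ has complexity at least $4$.\footnote{The complexity of a surface of genus $\gamma$ with $n$ ends is $3\gamma-3+n$.} Every quasi-isometry $\curveg(V)\to\curveg(V')$ is at bounded distance from the map induced by a homeomorphism $V\to V'$.
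\end{fact}

Call a core \emph{large} if it has complexity at least $4$ and at most one extra puncture. Say that a core $W$ is \emph{controlled} by $f$ if the sets $\pi_{\Phi(W)}(f(\loopg(W)\cap\loopg_c))$, for $c\in\curveg(W)$, have diameter bounded independently of $c$.

\begin{lemma}\label{homeo}
Suppose that a large core $W$ is controlled by $f$ and that $W'=\Phi(W)$ is controlled by $g$. Then there is a homeomorphism $h_W\colon W\to W'$, taking $p$ to $p'$, that is uniformly close to $f$ on $\loopg(W)$. Up to isotopy, it is the only such homeomorphism at bounded distance from $f$.
\end{lemma}
\begin{proof}
By Lemma \ref{curvegraph}(a), $f$ and $g$ induce coarsely inverse, coarsely Lipschitz maps between $\curveg(W)$ and $\curveg(W')$. Fact \ref{RSfact} gives a homeomorphism $h\colon W\to W'$ that agrees with the boundary map of $f$ on $\EL(W)\subset\partial\loopg(W)$.

Suppose that $q=h^{-1}(p')$ is not $p$. Choose a loop $a$ in $W$ that is nonseparating in $W$ or, if $W$ is planar, encircles a single hole other than $q$. Let $\psi$ be pseudo-Anosov on the component of $W\setminus a$ containing $q$, and the identity elsewhere. Then $\psi$ has bounded orbits in $\loopg(W)$, since it fixes $a$. But $h\psi h^{-1}$ is pseudo-Anosov on a witness, so it has unbounded orbits in $\loopg(W')$. Take an ideal triangle with vertices in $\EL(W)$. The centers of its translates by powers of $\psi$ form a bounded set, while the centers of their images under $f$ do not. This is impossible, so $h(p)=p'$.

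Now $f$ and $h$ are uniform quasi-isometric embeddings of $\loopg(W)$ that agree on $\EL(W)$. They are uniformly close by Lemma \ref{curvegraph}(b). Uniqueness holds because a mapping class of $W$ acting trivially on $\EL(W)$ is trivial.
\end{proof}

By uniqueness and Lemma \ref{curvegraph}(c), if $W_1\subset W_2$ and both homeomorphisms are defined, then $h_{W_2}$ restricts to $h_{W_1}$ up to isotopy. Call a core \emph{flat} if it is planar, has no extra punctures, and has at least six boundary curves.

\begin{lemma}\label{flat}
If $W$ is flat, then $h_W$ is defined and $\Phi(W)$ is flat. Moreover, $\Sigma'$ has infinite genus.
\end{lemma}
\begin{proof}
By Lemma \ref{types}, $W'=\Phi(W)$ is planar with at most one extra puncture. Let $c$ be a curve of $W$. The side of $c$ away from $p$ contains at least two holes, so it reaches $\partial W$. Hence the side $W_1$ containing $p$ is a pair of pants or a core, and $\loopg(W)\cap\loopg_c=\loopg(W_1)$. In the first case this set is a point. In the second, its image is uniformly close to $\loopg(\Phi(W_1))$, and $\Phi(W_1)$ misses a curve of $W'$. So $W$ is controlled by $f$. The same argument shows that $W'$ is controlled by $g$.

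Each boundary curve of $W$ lies in the interior of a larger flat core $W_2$, obtained by attaching a nonseparating band to that curve. The map $h_{W_2}$ takes it to a curve, so the corresponding hole of $W'$ is not a puncture. Thus $W'$ is flat. Finally, $\Sigma$ has flat cores with arbitrarily many boundary curves. So does $\Sigma'$, and since their complements are connected, $\Sigma'$ has infinite genus.
\end{proof}

The roles of $\Sigma$ and $\Sigma'$ are now symmetric. Every nonseparating loop lies in a flat core, and more generally so does every planar core with no extra punctures.

\begin{lemma}\label{link}
Any two flat cores $W_1,W_2$ are joined by a sequence of flat cores in which consecutive terms are nested. If both contain a loop $a$, then all terms can be chosen to contain $a$.
\end{lemma}
\begin{proof}
If no loop is given, omit $a$ in what follows. Choose a compact subsurface of large genus, with one boundary curve, that is disjoint from $W_1\cup W_2$. In it choose disjoint seven-holed spheres $P_1,P_2$ whose union does not separate it. Consider tethers to a fixed boundary curve of $P_1$ or of $P_2$ that are otherwise disjoint from $a\cup P_1\cup P_2$. For a tether $t$ to $P_j$, a neighborhood $W(t)$ of $a\cup t\cup P_j$ is a flat core.

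If $t_1,t_2$ are disjoint tethers to $P_1,P_2$ respectively, then $W(t_1)$ and $W(t_2)$ lie in a common flat core. Two disjoint tethers to $P_1$ are both disjoint from some tether to $P_2$. So all the cores $W(t)$ are joined by sequences of the required kind. Finally, let $t$ be a tether to $P_1$ that crosses $\partial W_j$ exactly once. A neighborhood of $W_j\cup t\cup P_1$ is a flat core containing both $W_j$ and $W(t)$.
\end{proof}

Hence the maps $h_W$, for flat $W$, all have the same orientation sign $\epsilon=\pm1$. Also, for a nonseparating loop $a$, the restriction of $h_W$ to the pair of pants $F(a)$ does not depend on the flat core $W$ containing $a$. We write $h(a)=h_W(a)$.

\begin{lemma}\label{curves}
There is a bijection $c\mapsto h(c)$ between the nonseparating curves of $\Sigma$ and those of $\Sigma'$ such that $f(\loopg_c)$ and $\loopg_{h(c)}$ are at uniformly bounded Hausdorff distance.
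\end{lemma}
\begin{proof}
Choose a side of $c$. The lasso $a_t$ of a tether $t$ to this side is a nonseparating loop, and $c$ is a boundary curve of $F(a_t)$. Let $c_t$ be the corresponding boundary curve of $F(h(a_t))$. If $a_t$ and $a_{t'}$ lie in a common flat core $W$, then $c_t=h_W(c)=c_{t'}$.

We claim that $c_t$ does not depend on $t$. It suffices to compare disjoint tethers $t,t'$. Some component of $\Sigma\setminus(c\cup t\cup t')$ has infinite genus. Since $c$ is nonseparating, this component borders $t$ or $t'$. Choose a tether $t''$ that runs through it and passes once over a handle. Neither $c\cup t\cup t''$ nor $c\cup t'\cup t''$ separates, and both have planar neighborhoods. So $a_{t''}$ shares a flat core with $a_t$ and another with $a_{t'}$. This proves the claim. Write $h(c)=c_t$.

Let $y\in\loopg_c$, and choose $t$ disjoint from $y$. Some component of $\Sigma\setminus(c\cup t\cup y)$ has infinite genus, and it reaches $p$. In it choose a loop $y_1$ that passes once over a handle and has both ends in the same corner at $p$. Then $a_t$ and $y_1$ lie in a common flat core $W$. So $f(y)$ is uniformly close to $h_W(y_1)\in\loopg_{h(c)}$.

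The same construction for $g$ uses the maps $h_W^{-1}$ and takes $h(c)$ to $c$. This gives the reverse inclusion. By Lemma \ref{curvegraph}(c), a nonseparating curve $c'$ is determined by $\loopg_{c'}$ up to finite Hausdorff distance. So $h(c)$ does not depend on the side chosen, and $h$ is a bijection.
\end{proof}

\begin{lemma}\label{large}
The homeomorphism $h_W$ is defined for every large core $W$. It has sign $\epsilon$, and $h_W(c)=h(c)$ for every nonseparating curve $c$ of $\Sigma$ contained in $W$.
\end{lemma}
\begin{proof}
Let $W$ be a core with at most one extra puncture, and let $s$ be a curve of $W$. Suppose first that $s$ separates $p$ from $\Sigma\setminus W$. Then the side containing $p$ is a pair of pants or a core, and we argue as in Lemma \ref{flat}.

Otherwise, either $s$ is nonseparating in $\Sigma$, or its side away from $p$ lies in $W$ and therefore has positive genus. In both cases $\loopg_s\subset\loopg_c$ for a nonseparating curve $c$ in $W$. The curve $h(c)$ meets $\Phi(W)$, since otherwise $\loopg(W)$ would lie in a bounded neighborhood of $\loopg_c$. By Lemmas \ref{curves} and \ref{curvegraph}(c), $\pi_{\Phi(W)}(f(\loopg_s))$ has uniformly bounded diameter. So $W$ is controlled by $f$. By Lemma \ref{types} and symmetry, $\Phi(W)$ is controlled by $g$, and Lemma \ref{homeo} applies when $W$ is large.

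For the last assertions, take a lasso $a$ of $c$ in $W$. Attach a seven-holed sphere to $W$ along a tether, as at the end of the proof of Lemma \ref{link}. This gives a large core containing both $W$ and a flat core that contains $a$. Now use the compatibility of the maps $h_W$ under restriction.
\end{proof}

\section{Constructing a global homeomorphism}\label{global}

Cores need not exhaust $\Sigma$, because they cannot separate its non-isolated ends. So we cannot simply take a union of the maps $h_W$. Instead we extend $h$ to the whole curve graph.

\begin{lemma}\label{twist}
The bijection $h$ and its inverse preserve the relations $i=0$ and $i=1$. For all nonseparating curves $c$ and $d$,
\begin{equation}\label{conj}
h(T_c^{\pm1}d)=T_{h(c)}^{\pm\epsilon}h(d).
\end{equation}
\end{lemma}
\begin{proof}
Two curves meeting once lie in a large core. By Lemma \ref{large}, their images meet once, and $h(T_c^nd)=T_{h(c)}^{\epsilon n}h(d)$ for all $n$.

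Let $c,d$ be distinct and disjoint. Choose $e$ meeting each of them once. Then $T_c^ne$ meets $d$ once for every $n$, so $T_{h(c)}^nh(e)$ meets $h(d)$ once for every $n$. By \cite[Proposition 3.4]{FM},
\[ 1=i\bigl(T_{h(c)}^nh(e),h(d)\bigr)\ge |n|\,i(h(c),h(d))-1. \]
So $h(c)$ and $h(d)$ are disjoint. The same holds for $h^{-1}$ by symmetry. In particular (\ref{conj}) holds whenever $i(c,d)\le1$.

In general, choose a compact subsurface of genus at least $2$ in which both $c$ and $d$ are nonseparating. Its pure mapping class group is generated by twists about a finite set $A$ of nonseparating curves that pairwise meet at most once \cite[Section 4.4]{FM}. We may assume $c\in A$. For a word $w$ in these twists, let $w'$ be obtained by replacing each $T_e$ with $T_{h(e)}^\epsilon$. We claim that $h(wa)=w'h(a)$ for all $a\in A$. If this holds for $w$, and $e\in A$, then $i(we,wa)\le1$, and so
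\[ h(wT_e^{\pm1}a)=h(T_{we}^{\pm1}wa)=T_{w'h(e)}^{\pm\epsilon}w'h(a)=w'T_{h(e)}^{\pm\epsilon}h(a). \]
The claim follows by induction on length. Write $d=wc$. Applying the claim to $w$ and to $T_c^{\pm1}w$ gives (\ref{conj}).
\end{proof}

A homeomorphism of an infinite-genus surface that fixes every nonseparating curve fixes every curve. This is because a separating curve has a side of infinite genus, and that side is filled by nonseparating curves. Such a homeomorphism is therefore isotopic to the identity \cite{alexander}.

Let $\Gamma$ and $\Gamma'$ be the groups generated by the nonseparating twists of $\Sigma$ and $\Sigma'$. They act faithfully on nonseparating curves. So by Lemma \ref{twist}, conjugation by $h$ is an isomorphism $\theta\colon\Gamma\to\Gamma'$ with $\theta(T_c)=T_{h(c)}^\epsilon$.

\begin{lemma}\label{extend}
The bijection $h$ extends to an isomorphism from the curve graph of $\Sigma$ to that of $\Sigma'$.
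\end{lemma}
\begin{proof}
Let $s$ be a separating curve. On an infinite-genus side of $s$, choose a three-holed torus with boundary curves $s,d_1,d_2$, where $d_1$ and $d_2$ are distinct and nonseparating. It is a regular neighborhood of three disjoint curves $a_1,a_2,a_3$ and a curve $b$ meeting each of them once. The star relation \cite{gervais} reads
\[ (T_{a_1}T_{a_2}T_{a_3}T_b)^3=T_sT_{d_1}T_{d_2}. \]
In particular $T_s\in\Gamma$. By Lemma \ref{twist}, a regular neighborhood $N$ of the curves $h(a_j)$ and $h(b)$ is again a three-holed torus. So $\theta(T_sT_{d_1}T_{d_2})$ is the product of the three boundary twists of $N$, raised to the power $\epsilon$.

The curve $h(d_j)$ lies outside $N$. Suppose it were not isotopic to a boundary curve of $N$. Then some curve $e$ outside $N$ would cross it, and $T_eh(d_j)$ would be a nonseparating curve outside $N$ that crosses it. Applying $h^{-1}$ would give a curve that crosses $d_j$ and misses $a_1,a_2,a_3,b$, which is impossible.

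So $h(d_1)$ and $h(d_2)$ are two of the boundary curves of $N$, and $\theta(T_s)=T_{s'}^\epsilon$, where $s'$ is the third. The curve $s'$ is essential and non-peripheral because $\theta$ is injective. Put $h(s)=s'$. The same argument applies to $\theta^{-1}$, so $h$ is a bijection on all curves. Two curves are disjoint exactly when their twists commute, so $h$ is an isomorphism of curve graphs.
\end{proof}

\begin{fact}[\cite{BDR}, \cite{HMV}]\label{BDRfact}
Every isomorphism between the curve graphs of two infinite-type surfaces is induced by a homeomorphism.
\end{fact}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{extend} and Fact \ref{BDRfact}, there is a homeomorphism $\phi$ between the punctured surfaces that induces $h$ on curves. Let $a$ be a nonseparating loop. Then $\phi$ takes the two boundary curves of the pair of pants $F(a)$ to those of $F(h(a))$. The other side of these two curves has infinite genus, so $\phi(F(a))=F(h(a))$. Hence $\phi(p)=p'$, so that $\phi$ extends over the basepoint, and $\phi(a)=h(a)$.

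By Lemma \ref{homeo}, $h(a)$ is uniformly close to $f(a)$. Every loop is disjoint from a nonseparating loop, so $f$ and $\phi$ are uniformly close everywhere.

If $\phi_1$ is another homeomorphism at bounded distance from $f$, then $\loopg_{\phi_1(c)}$ and $\loopg_{\phi(c)}$ are at finite Hausdorff distance for every nonseparating curve $c$. So $\phi_1$ and $\phi$ agree on nonseparating curves, and they are isotopic.
\end{proof}

\end{document}
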